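\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\nH}{\nabla_H}
\newcommand{\dH}{\Delta_H}
\allowdisplaybreaks

\begin{document}

\title[Navier--Stokes equations with horizontal viscosity]{The 3D Navier--Stokes equations with only horizontal viscosity: \\ small $L^3$ data and the Prodi--Serrin condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem for the three-dimensional incompressible Navier--Stokes equations with no vertical viscosity. We prove that the strong solution with initial velocity $u_0\in H^1$ is global whenever $u_0$ is small in $L^3$, or only in weak $L^3$, however large $\partial_zu_0$ may be. We also prove that a strong solution can be continued as long as it satisfies the Ladyzhenskaya--Prodi--Serrin condition $u\in L^a(0,T;L^b)$, $\frac2a+\frac3b=1$, $b>3$. Finally, we construct weak solutions for bounded initial data of finite energy with no vertical regularity; they are global under the same smallness condition. The proofs carry over to the non-hydrostatic system the logarithmic method used by Cao, Li and Titi for the primitive equations. The main new ingredient is a corrector for the pressure, computed in the frame that moves with the local horizontal velocity.
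\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

In models of the ocean and the atmosphere, friction is represented by an eddy viscosity whose vertical coefficient is smaller than the horizontal one by several orders of magnitude, see Pedlosky \cite{PED}. If the vertical coefficient is dropped, and the horizontal one is normalized to be one, the Navier--Stokes equations become
\begin{eqnarray}
&\partial_tu+(u\cdot\nabla)u-\dH u+\nabla p=0,\qquad\nabla\cdot u=0,\label{1.1}\\
&u|_{t=0}=u_0.\label{1.2}
\end{eqnarray}
Here $x=(x_H,z)\in\R^2\times\R$, $\nH=(\partial_1,\partial_2)$ and $\dH=\partial_1^2+\partial_2^2$. We write $u=(v,w)$, where $v=(u_1,u_2)$ is the horizontal velocity and $w=u_3$ the vertical one.

For the equations with the full Laplacian, three facts are classical. Weak solutions exist without any differentiability of the data (Leray \cite{LER}). Strong solutions are global if the data are small in $\dot H^{1/2}$ (Fujita--Kato \cite{FK}), in $L^3$ (Kato \cite{KATO}), or in weak $L^3$ (see, e.g., Barraza \cite{BAR}). And a solution remains regular as long as
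\begin{equation}\label{LPS}
u\in L^a(0,T;L^b(\R^3)),\qquad\frac2a+\frac3b=1,\quad3<b\leq\infty,
\end{equation}
which is the criterion of Prodi \cite{PRO}, Serrin \cite{SER} and Ladyzhenskaya \cite{LAD}.

The existing theory of (\ref{1.1}) looks quite different. The energy inequality gives no compactness in $z$, so Leray's construction breaks down, see \cite[Chapter 6]{BCD}. Chemin--Desjardins--Gallagher--Grenier \cite{CDGG} constructed solutions for data with $s>\frac12$ vertical derivatives in $L^2$, globally in time if the data are small in this norm, and Iftimie \cite{IFT} proved uniqueness in that class. Paicu \cite{PAI} reached a Besov space with exactly half a vertical derivative, and Chemin--Zhang \cite{CZ} allowed, in addition, negative horizontal regularity. Global solutions are also known when the vertical velocity is large but the horizontal one is small in these spaces (Paicu--Zhang \cite{PZ}), and for large data that vary slowly in $z$ (Liu--Paicu--Zhang \cite{LPZ}, Gallagher--Yotopoulos \cite{GY}). All these results rest on norms that control the velocity uniformly on every horizontal plane. To the best of our knowledge, it has remained open whether Kato's smallness condition, or (\ref{LPS}) with any finite $b$, ensures regularity for (\ref{1.1})--(\ref{1.2}), and whether this problem can be solved, even locally in time, for all bounded data of finite energy.

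There is a structural reason for the use of such norms. The dilation
\begin{equation}\label{dil}
(v,w)(x_H,z)\longmapsto(v,\varepsilon w)(x_H,z/\varepsilon)
\end{equation}
preserves incompressibility and the balance between convection and viscosity, but it sends every $L^b$ norm with $b<\infty$ to zero as $\varepsilon\to0$. Smallness in $L^3$ therefore does not make the nonlinear term small, and one cannot argue by perturbing the heat flow. Flows that are thin in the sense of (\ref{dil}) are, however, almost hydrostatic (cf.\ Li--Titi--Yuan \cite{LTY}), and for the hydrostatic (primitive) equations with horizontal dissipation, Cao--Li--Titi \cite{CLT1,CLT2} proved global well-posedness for large data. They show that $\|v\|_q$ grows at most like $\sqrt q$, convert this into a logarithmic bound for $\|v\|_\infty^2$, and close the estimate of the first derivatives with a logarithmic Gronwall inequality. An earlier argument of this type is due to Cao--Wu \cite{CW}, for the 2D Boussinesq equations. For the 2D MHD equations with horizontal dissipation, see Cao--Regmi--Wu \cite{CRW} and the recent global regularity theorem of Li--Ye \cite{LY}. Our purpose is to use the method of \cite{CLT2} to answer the three questions above in the affirmative.

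We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$, and
$$
\|f\|_{3,\infty}=\sup_{s>0}s\,|\{|f|>s\}|^{1/3}\leq\|f\|_3.
$$
The space $L^r_zL^s_H$ is $L^r(\R_z;L^s(\R^2))$, and $H^\infty=\bigcap_mH^m(\R^3)$. Integrals with no indicated domain are taken over $\R^3$. We set $R_{ij}=\partial_i\partial_j(-\Delta)^{-1}$, and the pressure is always $p=\sum_{i,j=1}^3R_{ij}(u_iu_j)$.

\begin{definition}
A vector field $u$ is a strong solution to (\ref{1.1})--(\ref{1.2}) on $[0,T]$ if
$$
u\in L^\infty(0,T;H^1)\cap C([0,T];L^2),\quad\nH u\in L^2(0,T;H^1),\quad\partial_tu\in L^2(0,T;L^2),
$$
and (\ref{1.1})--(\ref{1.2}) hold almost everywhere. It is called smooth if $u\in C^1([0,T];H^m)$ for every $m$.
\end{definition}

\begin{definition}
A vector field $u\in C([0,T];L^2)$ with $\nH u\in L^2(0,T;L^2)$ is a weak solution on $[0,T]$ if it satisfies (\ref{1.1}) in the sense of distributions, (\ref{1.2}), and
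\begin{equation}\label{energy}
\|u(t)\|_2^2+2\int_0^t\|\nH u\|_2^2ds=\|u_0\|_2^2,\qquad0\leq t\leq T.
\end{equation}
\end{definition}

A solution on $[0,T^*)$ means a solution on $[0,T]$ for each $T<T^*$, and it is global if $T^*=\infty$. In the two theorems below, $c_0$ and $\varepsilon_0$ are absolute positive constants.

\begin{theorem}\label{thm1}
Let $u_0\in H^1(\R^3)$ be divergence free. Then (\ref{1.1})--(\ref{1.2}) has a unique strong solution on a maximal interval $[0,T^*)$, which is smooth if $u_0\in H^\infty$, and the following hold.

(i) If $\|u_0\|_{3,\infty}\leq\varepsilon_0$, and in particular if $\|u_0\|_3\leq\varepsilon_0$, then $T^*=\infty$.

(ii) If $T^*<\infty$, then $\|u(t)\|_4^8\geq c_0(T^*-t)^{-1}$ for all $t<T^*$, and
\begin{align*}
\int_0^{T^*}\|u\|_b^adt&=\infty,\quad\mbox{whenever }\frac2a+\frac3b=1,\ 3<b\leq\infty,\\
\int_0^{T^*}\|\nH u\|_b^adt&=\infty,\quad\mbox{whenever }\frac2a+\frac3b=2,\ 2\leq b\leq\infty.
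\end{align*}
\end{theorem}

\begin{theorem}\label{thm2}
Let $u_0\in L^2(\R^3)\cap L^\infty(\R^3)$ be divergence free and nonzero. Then (\ref{1.1})--(\ref{1.2}) has a weak solution on $[0,c_0\|u_0\|_4^{-8}]$, and it has a global weak solution if $\|u_0\|_{3,\infty}\leq\varepsilon_0$. For these solutions, $\sup_{q\geq2}\|u(t)\|_q/\sqrt q$ is bounded on bounded time intervals.
\end{theorem}

The last criterion in Theorem \ref{thm1} is the counterpart of that of Beir\~ao da Veiga \cite{BDV2}. To compare (i) with the earlier global results, fix a nonzero divergence free Schwartz field $(v_0,w_0)$ with $L^3$ norm at most $\varepsilon_0$. Then (i) applies to
$$
u_0^\varepsilon=\varepsilon^{-1/3}(v_0,\varepsilon w_0)(x_H,z/\varepsilon),\qquad0<\varepsilon\leq1.
$$
These data vary rapidly in $z$, and their horizontal part has size at least of order $\varepsilon^{-1/3}$ in the spaces of \cite{CDGG,PAI,CZ,PZ}. On the other hand, those papers cover some data that are large in weak $L^3$, so neither type of condition contains the other. We do not prove uniqueness in Theorem \ref{thm2}, nor existence for data that belong only to $L^2$ or $L^3$.

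The proof has two parts. In the first, we write the work $u\cdot\nabla p$ in terms of horizontal derivatives of functions whose \emph{full} gradient is controlled by $|u||\nH u|$. Related properties of the pressure were used in two dimensions in \cite{CW,CRW}. The three-dimensional Sobolev inequality, which is not available for $u$, can then be applied to these functions. In this way the $L^q$ energy method (see \cite{BDV1} for the case of full viscosity) bounds $u$ in $L^4$, and then in $L^q$ for each finite $q$.

Because of (\ref{dil}), no finite exponent directly controls $\partial_zu$. The second part supplies the bound $\|u\|_q\leq C\sqrt q$ that the method of \cite{CLT2} requires. In \cite{CLT1,CLT2} this bound relies on the unknown part of the pressure being independent of $z$. Here it would follow from $p\in L^2(0,T;L^\infty)$, which the first part just fails to give, and the resulting growth $q^{1/2+\delta}$ is too fast for the logarithmic Gronwall inequality. We remove the loss by subtracting from $v$ the response of the horizontal heat equation to the pressure force. The response is computed in a frame moving with an arbitrary velocity $\xi\in\R^2$, and only afterwards do we set $\xi=v(t,x)$. Its size does not depend on $\xi$, horizontal convection produces no error, and the terms created by the substitution are absorbed by the dissipation. Removing a rough term through an auxiliary parabolic equation is in the spirit of Zvonkin's transformation \cite{ZVO}.

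Section \ref{sec2} contains the auxiliary inequalities and the standard local theory. The two parts just described are carried out in sections \ref{sec3} and \ref{sec4}. Theorems \ref{thm1} and \ref{thm2} are proved in sections \ref{sec5} and \ref{sec6}, respectively, and the logarithmic Sobolev inequality that we use is proved in the Appendix.

\section{Preliminaries}\label{sec2}

The results of this section are known. We include the short proofs in order to have them in the exact form needed later.

\begin{lemma}\label{aniso}
For $2\leq r,s<\infty$, and functions on $\R^3$ that vanish at infinity,
\begin{align}
\|f\|_{L^\infty_zL^r_H}^r&\leq r\int|f|^{r-1}|\partial_zf|dx,\qquad\|f\|_{L^\infty_zL^4_H}\leq C\|\nabla f\|_2,\label{2.1}\\
\|f\|_{L^2_zL^s_H}&\leq C_s\|f\|_2^{2/s}\|\nH f\|_2^{1-2/s},\label{2.2}\\
\int|fgh|dx&\leq C\big(\|f\|_2\|\partial_zf\|_2\|g\|_2\|\nH g\|_2\|h\|_2\|\nH h\|_2\big)^{1/2}.\label{2.3}
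\end{align}
\end{lemma}

\begin{proof}
The first inequality follows by integrating $\partial_z|f|^r$. For $r=4$, its right-hand side is at most $4\|f\|_6^3\|\partial_zf\|_2\leq C\|\nabla f\|_2^4$. For (\ref{2.2}), use the Gagliardo--Nirenberg inequality on each horizontal plane and the H\"older inequality in $z$. The cases $r=2$ and $s=4$ give (\ref{2.3}).
\end{proof}

The next lemma is the Hardy type inequality of Strichartz \cite{STR}, together with its dual. It also follows from the Young and H\"older inequalities in Lorentz spaces.

\begin{lemma}\label{hardy}
Let $\mathcal If=|x|^{-2}*f$ on $\R^3$. Then
$$
\|g\,\mathcal If\|_2+\|\mathcal I(gf)\|_2\leq C\|g\|_{3,\infty}\|f\|_2.
$$
\end{lemma}

The following two lemmas are versions of the logarithmic Sobolev and Gronwall inequalities of \cite{CLT2}. The first, which is of Brezis--Gallouet type \cite{BG}, is proved in the Appendix.

\begin{lemma}\label{logsob}
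Let $\mathcal N=\|f\|_{H^1}+\|\nH f\|_{H^1}<\infty$. Then $\|f\|_\infty\leq C\mathcal N$, and
$$
\|f\|_\infty\leq C\left(1+\sup_{q\geq2}\frac{\|f\|_q}{\sqrt q}\right)\log^{1/2}(e+\mathcal N).
$$
\end{lemma}

\begin{lemma}\label{loggron}
Let $A\geq e$ be absolutely continuous and $B\geq0$ be integrable on $[0,T]$, with $A'+B\leq KA\log(A+B)$. Then $\sup A+\int_0^TBdt$ is bounded in terms of upper bounds for $K$, $T$ and $A(0)$.
\end{lemma}

\begin{proof}
Since $\log(A+B)\leq\log A+\sqrt{B/A}$, we have
$$
(\log A)'+\frac B{2A}\leq K\log A+\frac{K^2}2.
$$
This bounds $\log A$ and $\int_0^TB/A\,dt$, and hence $\int_0^TBdt$.
\end{proof}

We shall also use the commutator lemma of Friedrichs and DiPerna--Lions \cite{DL} in one variable.

\begin{lemma}\label{comm}
Let $J_\varepsilon$ be the convolution in $z$ with a standard mollifier $j_\varepsilon$. If $w,\partial_zw\in L^2$ and $f\in L^4$ on $(0,T)\times\R^3$, then $\partial_z[J_\varepsilon(wf)-wJ_\varepsilon f]\to0$ in $L^{4/3}((0,T)\times\R^3)$ as $\varepsilon\to0$.
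\end{lemma}

\begin{proof}
The expression equals $\int_\R j_\varepsilon'(s)(w(z-s)-w(z))f(z-s)ds-\partial_zwJ_\varepsilon f$, so its norm is at most $C\|\partial_zw\|_{L^2}\|f\|_{L^4}$. It tends to zero if $f\in C_0^\infty$, and the general case follows by density.
\end{proof}

For divergence free $u_0\in H^\infty$, the energy method for the Euler equations (see \cite[Chapter 3]{MB}) applies to (\ref{1.1}), because the viscous term has a favorable sign. It gives a local smooth solution, which satisfies (\ref{energy}) and can be continued as long as its $H^3$ norm stays bounded. We set
$$
X_m=\|u\|_{H^m},\qquad B_m=\|\nH u\|_{H^m}.
$$

\begin{proposition}\label{local}
Smooth solutions satisfy
\begin{equation}\label{H1}
\frac d{dt}X_1^2+B_1^2\leq C\min\{\|u\|_\infty^2,X_1^4\}X_1^2.
\end{equation}
A smooth solution on a bounded interval $[0,T)$ with $\int_0^TB_1^2dt<\infty$ extends smoothly beyond $T$. Strong solutions are unique.
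\end{proposition}

\begin{proof}
The quantity $\frac12\frac d{dt}X_m^2+B_m^2$ is a linear combination of the integrals
$$
\int\partial^\beta u_j\,\partial^{\alpha-\beta}\partial_ju\cdot\partial^\alpha u\,dx,\qquad0\neq\beta\leq\alpha,\quad k=|\alpha|\leq m.
$$
If $j\leq2$, the second factor contains a horizontal derivative. If $j=3$, the first one does, since $\partial_zw=-\nH\cdot v$. Each term is thus an integral of a product of components of $\nH\nabla^lu$, $\nabla^{k-l}u$ and $\nabla^ku$, with $0\leq l<k$. By (\ref{2.3}) it is at most
$$
C(B_lB_{l+1}X_{k-l}B_{k-l}X_kB_k)^{1/2}.
$$
For $m=1$, this is bounded by $CX_1^{3/2}B_1^{3/2}$. Integrating the horizontal derivative by parts gives instead the bound $C\|u\|_\infty X_1B_1$. Now (\ref{H1}) follows from the Young inequality. For $m\geq2$, one of the indices $l+1$ and $k-l$ is less than $m$, so that each term is at most $CB_{m-1}X_mB_m$. Hence
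$$
\frac d{dt}X_m^2+B_m^2\leq C_mB_{m-1}^2X_m^2,
$$
and the cases $m=2,3$ give the second assertion.

Let $U$ be the difference of a strong solution $u$ and another one. By (\ref{2.3}) and $\|\partial_zU_3\|_2\leq C\|\nH U\|_2$,
\begin{align*}
\frac12\frac d{dt}\|U\|_2^2+\|\nH U\|_2^2&\leq\int\big(|\nH u||U|^2+|U_3||\partial_zu||U|\big)dx\\
&\leq C(X_1+B_1)\|U\|_2\|\nH U\|_2.
\end{align*}
Uniqueness follows from the Gronwall inequality.
\end{proof}

\section{A priori estimates in Lebesgue spaces}\label{sec3}

In this section, $u$ is a strong solution on $[0,T]$. By Lemma \ref{logsob}, $u\in L^2(0,T;L^\infty)$. The estimates are organized around the quantity
$$
\D(t)=\int|u|^2|\nH u|^2dx.
$$
We begin with the pressure. With $i,j$ running over $\{1,2\}$, and repeated indices summed, put $S_{ij}=v_iv_j-\delta_{ij}w^2$ and
$$
\Pi=R_{ij}S_{ij}+2R_{i3}(wv_i),\qquad\sigma_i=R_{j3}S_{ij}-2R_{jj}(wv_i),\qquad P=(\Pi,\sigma,w^2).
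$$

\begin{proposition}\label{pres}
We have
\begin{eqnarray}
&p=\Pi-w^2,\qquad\partial_z\Pi=\nH\cdot(\sigma-2wv),\label{3.1}\\
&u\cdot\nabla p=v\cdot\nH(\Pi-2w^2)+w\nH\cdot\sigma.\label{3.2}
\end{eqnarray}
Moreover, for $1<r<\infty$,
\begin{equation}\label{3.3}
\|P\|_r\leq C_r\|u\|_{2r}^2,\qquad\|\nabla P\|_2^2\leq C\D,\qquad|P|\leq C\mathcal I(|u||\nH u|).
\end{equation}
\end{proposition}

\begin{proof}
Both identities in (\ref{3.1}) follow from $R_{33}=-\mathrm{Id}-R_{11}-R_{22}$, since
$$
\partial_z\Pi=\partial_i\big[R_{j3}S_{ij}+2R_{33}(wv_i)\big].
$$
Together with $\partial_zw=-\nH\cdot v$, they give $\partial_zp=\nH\cdot\sigma-2v\cdot\nH w$. Multiplying this by $w$ and adding $v\cdot\nH(\Pi-w^2)$, we get (\ref{3.2}).

The first bound in (\ref{3.3}) is the Calder\'on--Zygmund inequality. Each term of $\Pi$ and $\sigma$ has the form $\partial_k(-\Delta)^{-1}F$, where $F$ is a horizontal derivative of a product of two components of $u$, and so $|F|\leq C|u||\nH u|$. The function
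$$
w^2=-\sum_{k=1}^3\partial_k(-\Delta)^{-1}(2w\partial_kw)
$$
has a representation of the same kind, because $|\nabla w|\leq C|\nH u|$. The operator $\nabla\partial_k(-\Delta)^{-1}$ is bounded on $L^2$, and the kernel of $\partial_k(-\Delta)^{-1}$ is bounded by $|x|^{-2}$. This gives the other two bounds.
\end{proof}

Let $\rho(s)$ be one of the weights $s^{q-2}$, $q\geq4$, or $s^2/(k^2+s^2)$, $k>0$. Then $0\leq s\rho'(s)\leq\gamma\rho(s)$, with $\gamma=q-2$ and $\gamma=2$, respectively. Set $\Phi(s)=\int_0^sr\rho(r)dr$. Multiply (\ref{1.1}) by $\rho(|u|)u$, use (\ref{3.2}), and integrate by parts in the horizontal variables. Since $|\nH(\rho(|u|)u)|\leq(1+\gamma)\rho(|u|)|\nH u|$, the result is
\begin{equation}\label{3.4}
\frac d{dt}\int\Phi(|u|)dx+\int\rho(|u|)|\nH u|^2dx\leq C\gamma\int\rho(|u|)|P||\nH u|dx.
\end{equation}
For $q=4$ and for the second weight, this computation is valid for strong solutions, as $\rho(|u|)u$ belongs to $L^\infty(0,T;L^2)$, and to $H^1$ for almost every $t$. The case $q>4$ will be used only for smooth solutions. In particular,
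\begin{equation}\label{3.5}
\frac d{dt}\|u\|_4^4+4\D\leq C\int|P||u|^2|\nH u|dx\leq C\big\||P||u|\big\|_2\D^{1/2}.
\end{equation}

\begin{proposition}\label{L4}
The following estimates hold:
\begin{align}
\frac d{dt}\|u\|_4^4+2\D&\leq C_b\|u\|_b^a\|u\|_4^4,&&\frac2a+\frac3b=1,\quad3<b\leq\infty,\label{3.6}\\
\frac d{dt}\|u\|_4^4+2\D&\leq C_b\|\nH u\|_b^a\|u\|_4^4,&&\frac2a+\frac3b=2,\quad2\leq b\leq\infty.\label{3.7}
\end{align}
There is an absolute constant $c_0>0$ such that $\int_0^T\D dt\leq\|u_0\|_4^4$ if $T\|u_0\|_4^8\leq c_0$.
\end{proposition}

\begin{proof}
Write $y=\|u\|_4^4$. By the Gagliardo--Nirenberg inequality in $\R^3$ and (\ref{3.3}),
$$
\big\||P||u|\big\|_2\leq C\|u\|_b\|P\|_2^{1-\frac3b}\|\nabla P\|_2^{\frac3b}\leq C\|u\|_by^{\frac12-\frac3{2b}}\D^{\frac3{2b}}.
$$
Inserting this in (\ref{3.5}) and using the Young inequality yields (\ref{3.6}). Next, (\ref{3.3}), (\ref{2.1}) and (\ref{2.2}) give $\big\||P||u|^2\big\|_1\leq Cy$ and
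$$
\big\||P||u|^2\big\|_2\leq\|P\|_{L^\infty_zL^4_H}\big\||u|^2\big\|_{L^2_zL^4_H}\leq Cy^{1/4}\D^{3/4}.
$$
By interpolation, the middle term of (\ref{3.5}) is at most $C\|\nH u\|_by^{1-\frac3{2b}}\D^{\frac3{2b}}$ for $b\geq2$, and (\ref{3.7}) follows.

For $b=4$, (\ref{3.6}) reads $y'+2\D\leq C_4y^3$. Take $c_0=(8C_4)^{-1}$. If $Ty(0)^2\leq c_0$, then $y\leq2y(0)$ on $[0,T]$, and $2\int_0^T\D dt\leq y(0)+8C_4Ty(0)^3\leq2y(0)$.
\end{proof}

For small data, the same bound holds without restriction on $T$.

\begin{proposition}\label{small}
There is an absolute constant $\varepsilon_1>0$ such that, if $\|u_0\|_{3,\infty}\leq\varepsilon_1$, then
$$
\|u(t)\|_{3,\infty}\leq3\|u_0\|_{3,\infty},\qquad\|u(t)\|_4^4+\int_0^t\D ds\leq\|u_0\|_4^4,\qquad0\leq t\leq T.
$$
\end{proposition}

\begin{proof}
Use (\ref{3.4}) with $\rho=|u|^2/(k^2+|u|^2)$, denote the corresponding $\Phi$ by $\Phi_k$, and set $h=\rho^{1/2}|\nH u|$. We have
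$$
|u||\nH u|\leq(k+|u|)h,\qquad k\rho^{1/2}\leq|u|,\qquad\rho\leq1.
$$
Hence, by (\ref{3.3}) and Lemma \ref{hardy},
$$
\|\rho^{1/2}P\|_2\leq C\big\||u|\mathcal Ih\big\|_2+C\|\mathcal I(|u|h)\|_2\leq C\|u\|_{3,\infty}\|h\|_2.
$$
In the same way, $\big\||P||u|\big\|_2\leq C\|u\|_{3,\infty}\D^{1/2}$. Thus (\ref{3.4}) and (\ref{3.5}) give
$$
\frac d{dt}\int\Phi_k(|u|)dx+\|h\|_2^2\leq C_*\|u\|_{3,\infty}\|h\|_2^2,\qquad\frac d{dt}\|u\|_4^4+4\D\leq C_*\|u\|_{3,\infty}\D,
$$
with $C_*$ independent of $k$. Put $\varepsilon_1=(7C_*)^{-1}$.

Suppose that $\|u\|_{3,\infty}\leq7\varepsilon_1$ on $[0,t_1)$. Then the second assertion holds on $[0,t_1]$, and $\int\Phi_k(|u|)dx$ is nonincreasing there. Since $\Phi_k(k)=\frac12(1-\log2)k^2\geq k^2/7$, we obtain, for $t\leq t_1$ and every $k>0$,
$$
\frac{k^2}7|\{|u(t)|>k\}|\leq\int\Phi_k(|u_0|)dx=\int_0^\infty\frac{s^3|\{|u_0|>s\}|}{k^2+s^2}ds\leq\frac\pi{2k}\|u_0\|_{3,\infty}^3.
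$$
So the first assertion also holds on $[0,t_1]$. Finally, $u\in C([0,T];L^3)$ and $\|f+g\|_{3,\infty}\leq2\|f\|_{3,\infty}+2\|g\|_3$. Therefore the bound $\|u\|_{3,\infty}\leq7\varepsilon_1$ persists a little beyond $t_1$ if $t_1<T$. By continuation from $t_1=0$, we can take $t_1=T$.
\end{proof}

From here until the end of section \ref{sec4}, $u$ is a \emph{smooth} solution on $[0,T]$, and $M$ is a number such that
\begin{equation}\label{M}
T+\|u_0\|_2+\|u_0\|_\infty+\int_0^T\D dt\leq M.
\end{equation}
Constants denoted by $C$ depend only on $M$.

\begin{proposition}\label{Lq}
For every $q\in[2,\infty)$, we have $\sup_{0\leq t\leq T}\|u\|_q\leq C_q$, where $C_q$ depends only on $q$ and $M$.
\end{proposition}

\begin{proof}
By (\ref{energy}) we may assume $q\geq4$. Let $f=|u|^{q/2}$. It follows from (\ref{3.4}) and the Cauchy--Schwarz inequality that
$$
\frac d{dt}\|f\|_2^2+\frac2q\|\nH f\|_2^2\leq C_q\int|P|^2|u|^{q-2}dx.
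$$
We estimate the two factors $P$ in different norms. Set $\alpha=1-\frac2q\geq\frac12$, so that $|u|^{q-2}=f^{2\alpha}$, and define $s\in(2,4]$ by $\frac2s=1-\frac1{4\alpha}$. Then $\frac14+\frac2q+\frac{2\alpha}s=1$ and $\frac2q+\alpha=1$. By the H\"older inequality in $x_H$ and in $z$, Lemma \ref{aniso} and (\ref{3.3}),
\begin{align*}
\int|P|^2f^{2\alpha}dx&\leq\|P\|_{L^\infty_zL^4_H}\|P\|_{q/2}\|f\|_{L^2_zL^s_H}^{2\alpha}\\
&\leq C_q\D^{1/2}\|f\|_2^{2-2\alpha}\|f\|_2^{2\alpha-\frac12}\|\nH f\|_2^{\frac12}.
\end{align*}
The Young inequality now gives $\frac d{dt}\|f\|_2^2\leq C_q\D^{2/3}\|f\|_2^2$, and the conclusion follows from (\ref{M}).
\end{proof}

The vertical velocity satisfies a better estimate.

\begin{proposition}\label{wbd}
We have $\sup_{0\leq t\leq T}\|w\|_\infty\leq C$.
\end{proposition}

\begin{proof}
By (\ref{3.1}), the third component of (\ref{1.1}) is
$$
\partial_tw-\dH w=-\nH\cdot(wv)-\partial_z\Pi=\nH\cdot(wv-\sigma),
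$$
and $\|wv-\sigma\|_8\leq C$ by Proposition \ref{Lq}. Fix $t$. The field $(\tilde v,\tilde w)=u(t)-e^{t\dH}u_0$ is divergence free and bounded in $L^8$. Set $g_\tau=\dH e^{\tau\dH}\tilde w$. The Duhamel formula and $\partial_z\tilde w=-\nH\cdot\tilde v$ give, respectively,
$$
\|g_\tau\|_8\leq C\int_0^t(t-s+\tau)^{-3/2}ds\leq C\tau^{-1/2},\qquad\|\partial_zg_\tau\|_8\leq C\tau^{-3/2}.
$$
By the smoothing property of the two-dimensional heat kernel and (\ref{2.1}),
$$
\|g_{2\tau}\|_\infty\leq C\tau^{-1/8}\|g_\tau\|_{L^\infty_zL^8_H}\leq C\tau^{-1/8}\|g_\tau\|_8^{7/8}\|\partial_zg_\tau\|_8^{1/8}\leq C\tau^{-3/4}.
$$
Likewise $e^{\dH/2}\tilde w$ and its vertical derivative are bounded in $L^8$, so $\|e^{\dH}\tilde w\|_\infty\leq C$. It remains to write
$$
w(t)=e^{t\dH}w_0+e^{\dH}\tilde w-\int_0^1g_\tau d\tau.\qedhere
$$
\end{proof}

\section{Growth of the $L^q$ norms}\label{sec4}

We now show that the constant in Proposition \ref{Lq} can be taken to be $C\sqrt q$. Fix $q\geq q_0$, where $q_0\geq4$ is large and depends only on $M$. No constant $C$ in this section depends on $q$.

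Let $\eta$ be a standard mollifier on $\R^3$, and denote by $f^\flat$ the convolution of $f$ with $q^{24}\eta(q^8x)$. Set
$$
\Pi^\sharp=\Pi-\Pi^\flat,\qquad\zeta=\sigma-2wv.
$$
By (\ref{3.1}),
\begin{equation}\label{4.1}
p=\Pi^\flat+\Pi^\sharp-w^2,\qquad\partial_z\Pi^\flat=\nH\cdot\zeta^\flat.
\end{equation}

\begin{proposition}\label{split}
For $0\leq t\leq T$ and $k=0,1,2$,
\begin{eqnarray}
&\|\nabla^k\Pi^\flat\|_\infty+\|\nabla^k\zeta^\flat\|_\infty\leq Cq^{\frac18+8k},\label{4.2}\\
&\|\Pi^\sharp\|_2\leq C,\qquad\|\Pi^\sharp\|_{L^\infty_zL^4_H}^4\leq Cq^{-4}\D^{3/4}.\label{4.3}
\end{eqnarray}
\end{proposition}

\begin{proof}
By (\ref{3.3}) and Proposition \ref{Lq}, $\Pi$ and $\zeta$ are bounded in $L^2\cap L^{192}$. The Young inequality for convolutions gives (\ref{4.2}), as $(q^8)^{3/192}=q^{1/8}$. The first bound in (\ref{4.3}) is clear. Since $\|\Pi^\sharp\|_2\leq Cq^{-8}\|\nabla\Pi\|_2$, we have
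$$
\|\Pi^\sharp\|_6^6\leq\|\Pi^\sharp\|_2\|\Pi^\sharp\|_{10}^5\leq Cq^{-8}\D^{1/2}.
$$
By (\ref{2.1}), $\|\Pi^\sharp\|_{L^\infty_zL^4_H}^4\leq4\|\Pi^\sharp\|_6^3\|\partial_z\Pi^\sharp\|_2\leq Cq^{-4}\D^{3/4}$.
\end{proof}

Of the three parts of the pressure in (\ref{4.1}), $w^2$ is bounded and $\Pi^\sharp$ is small on every horizontal plane. The factor $q^{1/8}$ in the bound for $\Pi^\flat$ is the loss that has to be removed. Let
$$
\lambda=q^{3/4},
$$
and take $\chi_0\in C_0^\infty(\R^2)$ with $0\leq\chi_0\leq1$, $\chi_0(\xi)=1$ for $|\xi|\leq1$, and $\chi_0(\xi)=0$ for $|\xi|\geq2$. For $\xi\in\R^2$, define
\begin{align*}
Y(t,x,\xi)&=-\int_0^te^{-\lambda s}\big(\nH e^{s\dH}\Pi^\flat(t-s)\big)(x_H-s\xi,z)ds,\\
Z(t,x,\xi)&=\chi_0(\xi/\lambda)Y(t,x,\xi).
\end{align*}
These functions are $C^1$ in $t$ and smooth in $(x,\xi)$. Derivatives of $Y$ and $Z$ with respect to $t$ or $x$ are always taken with $\xi$ fixed.

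\begin{proposition}\label{corr}
The function $Z$ vanishes at $t=0$, and solves
\begin{equation}\label{4.4}
(\partial_t+\xi\cdot\nH-\dH)Z=-\lambda Z-\chi_0(\xi/\lambda)\nH\Pi^\flat.
\end{equation}
Uniformly in $(t,x,\xi)$, it satisfies
\begin{equation}\label{4.5}
\begin{gathered}
|Z|+|\nH\nabla_\xi Z|\leq Cq^{-1/4},\qquad|\nabla_\xi Z|\leq Cq^{-5/8},\\
|\nabla_\xi^2Z|\leq Cq^{-1},\qquad|\nH Z|+|\partial_zZ|\leq Cq^{1/4}.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Equation (\ref{4.4}) follows from the Duhamel formula. In the integral defining $Y$, a derivative in $\xi$ acts as $-s\nH$. Recall that $\|\nH^le^{s\dH}f\|_\infty\leq C_ls^{-l/2}\|f\|_\infty$. Therefore, for $0\leq k\leq j\leq2$, (\ref{4.2}) gives
$$
|\nH^k\nabla_\xi^jY|\leq Cq^{\frac18}\int_0^\infty e^{-\lambda s}s^{\frac{j-k-1}2}ds\leq Cq^{\frac18}\lambda^{-\frac{j-k+1}2}=Cq^{-\frac14-\frac38(j-k)}.
$$
By (\ref{4.1}), the integrands of both $\nH Y$ and $\partial_zY$ consist of second order \emph{horizontal} derivatives of $e^{s\dH}\Pi^\flat$ and $e^{s\dH}\zeta^\flat$. Using (\ref{4.2}) with $k=0$ and $k=2$, we find
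$$
|\nH Y|+|\partial_zY|\leq Cq^{\frac18}\int_0^\infty e^{-\lambda s}\min\{s^{-1},q^{16}\}ds\leq Cq^{\frac18}\log q\leq Cq^{\frac14}.
$$
Hence $Y$ satisfies (\ref{4.5}). Each derivative of the cut-off produces a factor $q^{-3/4}$, so $Z$ satisfies (\ref{4.5}) as well.
\end{proof}

Enlarge $q_0$ so that $|Z|\leq\frac12$ and $|\nabla_\xi Z|\leq\frac12$, and introduce the corrected velocity
$$
V(t,x)=v(t,x)-Z(t,x,v(t,x)).
$$
We write $\mathcal L=\partial_t+v\cdot\nH+w\partial_z-\dH$, so that $\mathcal Lv=-\nH p$. For a $2\times2$ matrix field $G$, we set $(\nH\cdot G)_i=\sum_j\partial_jG_{ij}$.

\begin{proposition}\label{eqV}
We have $\mathcal LV=\nH\cdot G+g$, where
\begin{align}
|G|&\leq C\big(1+|\Pi^\sharp|+q^{-1/2}|V|\big),\label{4.6}\\
|V||g|&\leq C\big(q^{1/2}|V|+q|\Pi^\sharp|^2+q^{-1/4}|\nH V|^2\big).\label{4.7}
\end{align}
\end{proposition}

\begin{proof}
In this proof, $Z$ and its partial derivatives are evaluated at $\xi=v(t,x)$. We also introduce the following functions of $(t,x)$ alone:
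$$
\chi=\chi_0(v/\lambda),\qquad\Theta_{ij}=(\partial_{\xi_j}Z_i)(t,x,v(t,x)).
$$
By the chain rule,
$$
\mathcal L[Z(t,x,v)]=(\partial_t+v\cdot\nH-\dH)Z+w\partial_zZ+\Theta\mathcal Lv-Q,
$$
where
$$
Q=\sum_{i=1}^2\Big(2(\partial_i\nabla_\xi Z)\partial_iv+\nabla_\xi^2Z[\partial_iv,\partial_iv]\Big).
$$
The first term on the right is given by (\ref{4.4}) with $\xi=v$. Consequently,
$$
\mathcal LV=-\nH p+\chi\nH\Pi^\flat+\Theta\nH p+\lambda Z-w\partial_zZ+Q=\nH\cdot G+g,
$$
with
\begin{align*}
G&=p\,\Theta-(p-\chi\Pi^\flat)\,\mathrm{Id},\\
g&=\lambda Z-w\partial_zZ+Q-p\nH\cdot\Theta-\Pi^\flat\nH\chi.
\end{align*}

By (\ref{4.1}), (\ref{4.2}) and Proposition \ref{wbd}, $|p|\leq Cq^{1/8}+|\Pi^\sharp|$. Hence $|p\,\Theta|\leq C(1+|\Pi^\sharp|)$. Moreover,
$$
p-\chi\Pi^\flat=\Pi^\sharp-w^2+(1-\chi)\Pi^\flat.
$$
Where $\chi\neq1$, we have $|V|\geq\lambda/2$, and thus $|\Pi^\flat|\leq Cq^{-5/8}|V|$. This proves (\ref{4.6}).

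For the terms of $g$, it follows from (\ref{4.5}) that
\begin{align*}
|\lambda Z|+|w\partial_zZ|&\leq Cq^{1/2},\\
|Q|+|\Pi^\flat\nH\chi|&\leq C\big(q^{-1/4}|\nH v|+q^{-1}|\nH v|^2\big),\\
|p\nH\cdot\Theta|&\leq C\big(q^{1/8}+|\Pi^\sharp|\big)\big(q^{-1/4}+q^{-1}|\nH v|\big).
\end{align*}
Since $\partial_iV=(\mathrm{Id}-\Theta)\partial_iv-\partial_iZ$, we also have $|\nH v|\leq2|\nH V|+Cq^{1/4}$. By the Young inequality, therefore,
$$
|g|\leq C\big(q^{1/2}+|\Pi^\sharp|^2+q^{-1}|\nH V|^2\big).
$$
Every term of $g$ vanishes where $|v|>2\lambda$, so $|V|\leq3q^{3/4}$ wherever $g\neq0$. This gives (\ref{4.7}).
\end{proof}

The following proposition is the central estimate of the paper.

\begin{proposition}\label{growth}
Every smooth solution satisfying (\ref{M}) obeys
$$
\sup_{0\leq t\leq T}\sup_{2\leq q<\infty}\frac{\|u\|_q}{\sqrt q}\leq C,
$$
where $C$ depends only on $M$.
\end{proposition}

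\begin{proof}
By (\ref{energy}) and Propositions \ref{Lq} and \ref{wbd}, it is enough to estimate $\|v\|_q$ for $q\geq q_0$. Set $W=(|V|-1)_+$. The set $\{W>0\}$ is contained in $\{|v|>\frac12\}$. It is therefore bounded, and its measure is at most $4M^2$ at each time.

On this set, let $\hat V=V/|V|$ and $\Psi=W^{q-1}\hat V$, and extend $\Psi$ by zero. We have the orthogonal decompositions
$$
\partial_iV=\hat V\partial_iW+|V|\partial_i\hat V,\qquad\partial_i\Psi=(q-1)W^{q-2}\hat V\partial_iW+W^{q-1}\partial_i\hat V.
$$
Hence
$$
\mathcal E:=\nH V:\nH\Psi=(q-1)W^{q-2}|\nH W|^2+W^{q-1}|V||\nH\hat V|^2,
$$
and, because $W\leq|V|$,
$$
|\nH\Psi|^2\leq qW^{q-2}\mathcal E,\qquad\frac{W^{q-1}}{|V|}|\nH V|^2\leq\mathcal E.
$$
From these two inequalities and Proposition \ref{eqV}, we obtain
\begin{align*}
|G:\nH\Psi|+|g\cdot\Psi|&\leq\frac14\mathcal E+qW^{q-2}|G|^2+\frac{W^{q-1}}{|V|}|V||g|\\
&\leq\Big(\frac14+Cq^{-1/4}\Big)\mathcal E+CW^{q-2}\big(q+W^2+q|\Pi^\sharp|^2\big).
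\end{align*}
We fix $q_0$ so large that the coefficient of $\mathcal E$ is at most $\frac12$.

Multiply the equation for $V$ by $q\Psi$ and integrate. The convection term drops out, since $\nabla\cdot u=0$. With $f=W^{q/2}$, we have $\frac q2\mathcal E\geq|\nH f|^2$, and so
\begin{equation}\label{4.8}
\frac d{dt}\|f\|_2^2+\|\nH f\|_2^2\leq Cq\int W^{q-2}(q+W^2)dx+Cq^2\int|\Pi^\sharp|^2W^{q-2}dx.
\end{equation}
Since $qW^{q-2}\leq W^q+q^{q/2}$ and $|\{W>0\}|\leq C$, the first term on the right is at most $Cq(\|f\|_2^2+q^{q/2})$. For the second one, we use $W^{q-2}\leq1+f^2$, (\ref{2.2}) and (\ref{4.3}):
\begin{align*}
Cq^2\int|\Pi^\sharp|^2W^{q-2}dx&\leq Cq^2+Cq^2\|\Pi^\sharp\|_{L^\infty_zL^4_H}^2\|f\|_2\|\nH f\|_2\\
&\leq Cq^2+\|\nH f\|_2^2+C\D^{3/4}\|f\|_2^2.
\end{align*}
Thus, by (\ref{4.8}), the function $y=\|W\|_q^q+q^{q/2}$ satisfies
$$
y'\leq C\big(q+\D^{3/4}\big)y.
$$
As $V=v$ at $t=0$, we conclude from (\ref{M}) that $y\leq e^{Cq}(M^q+q^{q/2})$, and hence $\|W\|_q\leq C\sqrt q$. Finally, $|v|\leq2W$ wherever $|v|\geq3$, so that
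$$
\|v\|_q^q\leq2^q\|W\|_q^q+3^{q-2}\|v\|_2^2,
$$
and the proposition follows.
\end{proof}

\section{Global existence and continuation of strong solutions}\label{sec5}

With Proposition \ref{growth} in hand, the logarithmic argument of \cite{CLT2} controls the first derivatives.

\begin{proposition}\label{H1bd}
Let $u$ be a smooth solution on $[0,T]$ satisfying (\ref{M}) and $\|u_0\|_{H^1}\leq M$. Then
$$
\sup_{0\leq t\leq T}X_1^2+\int_0^TB_1^2dt\leq C,
$$
where $C$ depends only on $M$.
\end{proposition}

\begin{proof}
Set $A=e+X_1^2$ and $B=B_1^2$. By Lemma \ref{logsob} and Proposition \ref{growth},
$$
\|u\|_\infty^2\leq C\log(A+B).
$$
Then (\ref{H1}) gives $A'+B\leq CA\log(A+B)$, and Lemma \ref{loggron} applies.
\end{proof}

Let $c_0$ be as in Proposition \ref{L4}, and set $\varepsilon_0=\varepsilon_1/3$, with $\varepsilon_1$ as in Proposition \ref{small}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
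We may assume that $u_0\neq0$. We first show that a strong solution exists on $[0,T_0]$, where $T_0=c_0\|u_0\|_4^{-8}$.

Let $u_0^n\in H^\infty$ be mollifications of $u_0$. Mollification does not increase the $H^1$ norm or any $L^q$ norm. Let $u^n$ be the corresponding smooth solutions, with maximal times $T_n$. In what follows, $C$ depends on $u_0$ but not on $n$.

By (\ref{H1}), in the form with $X_1^6$ on the right, and by Proposition \ref{local}, there is a $T_1\in(0,T_0)$, independent of $n$, such that $T_n>T_1$ and
\begin{equation}\label{5.1}
\sup_{0\leq t\leq T}\|u^n\|_{H^1}^2+\int_0^T\|\nH u^n\|_{H^1}^2dt\leq C
\end{equation}
for $T=T_1$. By the first inequality of Lemma \ref{logsob}, there are times $t_n\in[0,T_1]$ at which $\|u^n(t_n)\|_\infty\leq C$. For any $T<\min\{T_n,T_0\}$, Proposition \ref{L4} gives
$$
\int_0^T\!\!\int|u^n|^2|\nH u^n|^2dxdt\leq\|u_0\|_4^4.
$$
We can therefore apply Proposition \ref{H1bd} with initial time $t_n$, and find that (\ref{5.1}) holds for all such $T$, with a constant independent of $T$ and $n$. By Proposition \ref{local}, $T_n>T_0$, and (\ref{5.1}) holds for $T=T_0$.

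Since $\|\partial_tu^n\|_2\leq\|\dH u^n\|_2+\|u^n\|_\infty\|\nabla u^n\|_2$, the time derivatives are bounded in $L^2(0,T_0;L^2)$. By the Aubin--Lions lemma, a subsequence converges in $C([0,T_0];L^2_{\rm loc})$, and its limit is a strong solution on $[0,T_0]$.

Together with Proposition \ref{local}, this gives a unique maximal strong solution, which is smooth if $u_0\in H^\infty$. By weak continuity, $u(t)\in H^1$ for every $t<T^*$. Taking $u(t)$ as the initial velocity, we see that
\begin{equation}\label{5.2}
(T^*-t)\|u(t)\|_4^8\geq c_0,\qquad\mbox{if }T^*<\infty.
\end{equation}
If $\|u_0\|_{3,\infty}\leq\varepsilon_0$, then $\|u\|_4$ is bounded by Proposition \ref{small}, and (\ref{5.2}) forces $T^*=\infty$. This proves (i). If $T^*<\infty$ and one of the integrals in (ii) were finite, then (\ref{3.6}) or (\ref{3.7}) would bound $\|u\|_4$ on $[0,T^*)$, contradicting (\ref{5.2}). This proves (ii).
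\end{proof}

\section{Existence of weak solutions}\label{sec6}

Proposition \ref{growth} involves no derivative of the initial data, so it applies uniformly to the mollifications of a bounded $u_0$. It gives no compactness in $z$ by itself. We show instead that the strong convergence of the initial data is propagated in time, by estimating the energy defect, as L.~Lions--Masmoudi type arguments do for other models (see \cite{LM}). The estimate is closed by the argument of Yudovich \cite{YUD}, for which the growth $\sqrt q$ is exactly what is needed.

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Let $u_0^n\in H^\infty$ be mollifications of $u_0$, and let $u^n$ be the corresponding smooth solutions. Take $T=c_0\|u_0\|_4^{-8}$. If $\|u_0\|_{3,\infty}\leq\varepsilon_0$, take instead any finite $T$; in this case $\|u_0^n\|_{3,\infty}\leq\varepsilon_1$ for large $n$, since $u_0^n\to u_0$ in $L^3$. By Theorem \ref{thm1} and its proof, $u^n$ exists on $[0,T]$. By Propositions \ref{L4} and \ref{small}, it satisfies (\ref{M}) with $M$ independent of $n$. Hence
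\begin{equation}\label{6.1}
\sup_{0\leq t\leq T}\|u^n\|_q\leq C\sqrt q,\qquad2\leq q<\infty.
\end{equation}

\emph{Step 1. The weak limit.} By (\ref{energy}) and (\ref{6.1}), $\nH u^n$ is bounded in $L^2(0,T;L^2)$, and $\partial_tu^n$ is bounded in $L^2(0,T;H^{-1})$. Along a subsequence, $u^n(t)\rightharpoonup u(t)$ in $L^2$ for every $t$, and $\nH u^n\rightharpoonup\nH u$ in $L^2(0,T;L^2)$. The limit $u=(v,w)$ is weakly continuous in $L^2$, is divergence free, and satisfies (\ref{6.1}).

Set $U^n=u^n-u$. We may assume that $U^n\otimes U^n\rightharpoonup\mathcal R$ in $L^2(0,T;L^2)$. Since $\partial_zw^n=-\nH\cdot v^n$, the sequence $w^n$ is bounded in $L^2(0,T;H^1)$, and it converges strongly in $L^2(0,T;L^2_{\rm loc})$ by the Aubin--Lions lemma. Therefore the third row and the third column of $\mathcal R$ vanish. For some $\bar p\in L^2(0,T;L^2)$, we have
\begin{equation}\label{6.2}
\partial_tu+\nabla\cdot(u\otimes u+\mathcal R)-\dH u+\nabla\bar p=0.
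\end{equation}

\emph{Step 2. The energy balance of the limit.} We claim that, for all $t\in[0,T]$,
\begin{equation}\label{6.3}
\frac12\|u(t)\|_2^2+\int_0^t\|\nH u\|_2^2ds=\frac12\|u_0\|_2^2+\int_0^t\!\!\int\sum_{i,j=1}^2\mathcal R_{ij}\partial_jv_i\,dxds.
\end{equation}
Indeed, let $u_\varepsilon=J_\varepsilon u$, with $J_\varepsilon$ as in Lemma \ref{comm}. Then $u_\varepsilon\in L^2(0,T;H^1)$ and $\partial_tu_\varepsilon\in L^2(0,T;H^{-1})$, so we may apply $J_\varepsilon$ to (\ref{6.2}) and test with $u_\varepsilon$. The pressure term vanishes, and the terms that do not come from $u\otimes u$ converge to those in (\ref{6.3}). Since $\int(u\cdot\nabla)u_\varepsilon\cdot u_\varepsilon dx=0$, the contribution of $u\otimes u$ is the time integral of
$$
\sum_{j=1}^2\int\big[J_\varepsilon(v_ju)-v_ju_\varepsilon\big]\cdot\partial_ju_\varepsilon dx-\int\partial_z\big[J_\varepsilon(wu)-wu_\varepsilon\big]\cdot u_\varepsilon dx.
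$$
As $u\in L^4((0,T)\times\R^3)$, the first bracket tends to zero in $L^2((0,T)\times\R^3)$, and the time integral of the last term tends to zero by Lemma \ref{comm}. This proves (\ref{6.3}).

\emph{Step 3. The defect vanishes.} Fix $t$, and subtract (\ref{6.3}) from one half of the energy equality for $u^n$. By the weak convergences of Step 1, and because $u_0^n\to u_0$ in $L^2$,
\begin{align*}
\frac12\|U^n(t)\|_2^2+\int_0^t\|\nH U^n\|_2^2ds&=-\int_0^t\!\!\int\sum_{i,j=1}^2U_i^nU_j^n\partial_jv_i\,dxds+o(1)\\
&\leq C\int_0^t\!\!\int|v||U^n||\nH U^n|dxds+o(1),
\end{align*}
as $n\to\infty$. In the last line we integrated by parts in $x_H$. For $q>2$, (\ref{6.1}) gives
$$
\int|v|^2|U^n|^2dx\leq\|v\|_{2q}^2\|U^n\|_2^{2-\frac4q}\|U^n\|_4^{\frac4q}\leq Cq\|U^n\|_2^{2-\frac4q}.
$$
Let $y(t)=\limsup_{n\to\infty}\|U^n(t)\|_2^2$. By the Cauchy--Schwarz inequality and Fatou's lemma for uniformly bounded sequences,
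$$
y(t)\leq C_1q\int_0^ty^{1-\frac2q}ds,
$$
with $C_1$ independent of $q$ and $t$. If $y=0$ on $[0,t_0]$, it follows that $y(t)\leq(2C_1(t-t_0))^{q/2}$ for $t\geq t_0$. Letting $q\to\infty$, we get $y(t)=0$ for $t<t_0+(2C_1)^{-1}$. Starting from $t_0=0$, finitely many such steps give $y\equiv0$ on $[0,T]$.

Thus $\mathcal R=0$. Now (\ref{6.2}) is (\ref{1.1}), and (\ref{6.3}) is (\ref{energy}). The latter, combined with weak continuity, implies $u\in C([0,T];L^2)$. When $\|u_0\|_{3,\infty}\leq\varepsilon_0$, a diagonal argument over $T=1,2,\dots$ gives a global solution.
\end{proof}

\section{Appendix: proof of the logarithmic Sobolev inequality}

\begin{proof}[Proof of Lemma \ref{logsob}]
For $N\geq1$, let $S_Nf$ have Fourier transform $\psi(k/N)\hat f(k)$, where $\psi\in C_0^\infty(\R^3)$, $0\leq\psi\leq1$, and $\psi=1$ on the unit ball. Integrating first in $k_3$, we find
$$
\int_{|k|\geq N}\frac{dk}{|k|^2(1+|k_H|^2)}\leq N^{-\frac12}\int\frac{dk}{|k|^{\frac32}(1+|k_H|^2)}=CN^{-\frac12}\int_{\R^2}\frac{dk_H}{|k_H|^{\frac12}(1+|k_H|^2)},
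$$
and the last integral is finite. By the Cauchy--Schwarz inequality, $\|f-S_Nf\|_\infty\leq CN^{-1/4}\mathcal N$. Combining this with the Young inequality for convolutions gives
$$
\|f\|_\infty\leq CN^{3/q}\|f\|_q+CN^{-1/4}\mathcal N,
$$
with $C$ independent of $q\geq2$. The choice $N=1$, $q=2$ gives the first inequality of the lemma, and the choice $N=(e+\mathcal N)^4$, $q=\log N$ gives the second.
\end{proof}

\end{document}
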